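\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\Gamma}
\newcommand{\din}{\partial_{\mathit{in}}}
\newcommand{\dout}{\partial_{\mathit{out}}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\Mod}{\mathit{Mod}}
\newcommand{\Diff}{\mathit{Diff}}
\newcommand{\vol}{\mathrm{vol}}

\begin{document}

\title{The Viterbo isomorphism in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In \cite{Godin} Godin let the twisted homology of the moduli spaces of Riemann surfaces act on the homology of the free loop space of a closed oriented manifold $M$. We prove that Viterbo's isomorphism identifies her operations with those of Floer theory on $T^*M$. This holds in every genus, for every homology class of moduli space, and for open as well as closed strings. It follows that an exact spin Lagrangian in a Liouville domain gives a map from symplectic homology to loop homology which respects all of these operations.
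\end{abstract}

\section{Introduction}

Fix a closed connected oriented manifold $M$ of dimension $d$, with free loop space $LM$. All homology groups have coefficients in a field $k$.

There are two ways of making Riemann surfaces act on $H_*LM$. The first is string topology. It began with the loop product of Chas and Sullivan \cite{CS}, which Godin \cite{Godin} extended to an open-closed homological conformal field theory on $(H_*LM,H_*M)$. Her operations are Thom collapses indexed by families of fat graphs. The second is Floer theory. By work of Viterbo \cite{Viterbo}, Salamon and Weber \cite{SW}, Abbondandolo and Schwarz \cite{AS06} and Abouzaid \cite{Abouzaid}, there is an isomorphism
\[
\Psi: SH_*(T^*M)\longrightarrow H_*LM .
\]
Here the signs in symplectic homology are twisted by $w_2(M)$, as Kragh \cite{Kragh} showed they must be. A family of Riemann surfaces acts on the left-hand side by counting solutions of Floer's equation \cite{SS,AGV}.

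The two actions have long been expected to agree; see \cite{CohenSchwarz,CL}. Abbondandolo and Schwarz \cite{AS10} proved this for the product, and Abouzaid \cite{Abouzaid} for the Batalin-Vilkovisky structure, that is, in genus zero with one output. Ritter \cite{Ritter} treated the operation of a single surface, which vanishes in positive genus by a theorem of Tamanoi \cite{Tamanoi}. The string side has since been rebuilt by homotopical methods \cite{Bianchi}, but we know of no comparison with Floer theory for families of positive genus. This paper gives the comparison for all families.

\subsection{Main result and examples}

\begin{theorem}\label{thm:main}
The isomorphism $\Psi$ carries the open-closed Floer operations on the pair $(SH_*(T^*M),H_*M)$ to Godin's operations on $(H_*LM,H_*M)$.
\end{theorem}

Here is the precise meaning of this statement. Let $S$ be an open-closed cobordism with \emph{positive boundary}: no component has only incoming boundary. We leave out components which are discs or annuli with entirely free boundary, so that
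\[
\fM_S=B\Diff(S;\din S\sqcup\dout S)\simeq B\Mod(S).
\]
We shrink each incoming or outgoing interval to a marked point on the boundary. Then $\din S$ and $\dout S$ are unions of circles and points, and $M^{\din S}$ and $M^{\dout S}$ are products of copies of $LM$ and $M$. With $\chi_S=H_*(S,\din S;\R)$, Godin's operation is a map
\[
\mu_S: H_*(\fM_S;\det(\chi_S)^{\otimes d})\otimes H_*(M^{\din S})\longrightarrow H_*(M^{\dout S}).
\]
Let $SH^{\din S}$ be the tensor product of one copy of $SH_*(T^*M)$ for each incoming circle and one copy of $H_*M$ for each incoming point. The latter is the Floer homology of the zero section. Define $SH^{\dout S}$ likewise. Floer theory gives a map
\[
\nu_S: H_*(\fM_S;o_S)\otimes SH^{\din S}\longrightarrow SH^{\dout S},
\]
where $o_S$ is a local system of orientations. We construct an isomorphism $o_S\cong\det(\chi_S)^{\otimes d}$ which depends only on $S$ and $d$. Theorem \ref{thm:main} says that under this isomorphism
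\begin{equation}\label{eq:main}
\Psi\circ\nu_S=\mu_S\circ(1\otimes\Psi),
\end{equation}
where $\Psi$ is applied to every factor $SH_*(T^*M)$.

The cotangent bundle is the local model for any exact Lagrangian, and the theorem extends accordingly.

\begin{theorem}\label{thm:exact}
Let $M$ be an exact Lagrangian submanifold of a Liouville domain $W$. Assume that $M$ is spin or that $k$ has characteristic two. Let $\Psi_W:SH_*(W)\to H_*LM$ count half-cylinders with boundary on $M$. Then \eqref{eq:main} holds for $\Psi_W$ and the Floer operations of the pair $(W,M)$.
\end{theorem}

Information also flows back to string topology. The next statement was known for the degree zero homology of $\fM_S$ and closed strings \cite{Tamanoi}.

\begin{corollary}\label{cor:constant}
Let $S$ be connected, with at least two boundary components which are not incoming circles. Then $\mu_S$ takes its values in the homology of the constant loops.
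\end{corollary}

The proof computes both sides of \eqref{eq:main} by one finite-dimensional problem. Put a flat connection on the trivial $M$-bundle over the surface, in such a way that the incoming loops are horizontal. The operation counts the horizontal sections which extend these loops.

\begin{example}
On the pair of pants, let $g\in\Diff(M)$ be the holonomy along an arc joining the base points of the two incoming circles. Loops $\gamma_1,\gamma_2$ have a horizontal extension exactly when $g(\gamma_1(0))=\gamma_2(0)$. This is the intersection which defines the loop product.
\end{example}

\begin{example}
Let $M=\R/\Z$ and let $S$ be connected with $\din S\neq\emptyset$. A closed $1$-form which restricts to $d\gamma$ on the incoming circles is such a connection. The obstruction to a horizontal extension lies in the torus $H^1(S,\din S;\R/\Z)$. Hence the Floer operations of $T^*S^1$, in any genus, are given by zero sets of sections of this torus bundle.
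\end{example}

\subsection{Conjectures}

Like Godin's theory, our comparison is homological and has the single brane $M$. We expect the two extensions below, and we prove neither.

\begin{conjecture}
Theorem \ref{thm:main} lifts to an equivalence of field theories on chains.
\end{conjecture}

\begin{conjecture}
Theorem \ref{thm:main} holds with arbitrary closed submanifolds of $M$ as branes, with wrapped Floer homology of their conormal bundles on the symplectic side.
\end{conjecture}

\subsection{Tools and methods}

One might try to compare surfaces with graphs by letting the surfaces degenerate, as Fukaya and Oh \cite{FO} did for discs. Instead we keep the surface fixed and deform the Hamiltonian term of Floer's equation.

A vector field on $M$ is a Hamiltonian on $T^*M$ which is linear on the fibres. So a connection with structure group $\Diff(M)$ is a Hamiltonian term. If it is flat and the incoming loops are horizontal, every solution has energy zero. The Floer moduli space is then equal to the space of horizontal sections. These connections exist in families because a surface with positive boundary retracts to a graph containing its incoming boundary.

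In section \ref{sec:graphs} we show that horizontal sections compute Godin's operations. In section \ref{sec:floer} we set up a Floer problem on compact surfaces and show that we may deform its data as needed. Section \ref{sec:flat} solves this problem for flat connections and compares orientations. In section \ref{sec:gluing} we relate it to $\nu_S$ and prove the results above. The a priori estimates are in the appendix.

Several ingredients are borrowed. Half-cylinders with boundary on moving fibres come from \cite{AS06}, and those with boundary on the zero section from \cite{CL,Abouzaid}. Seidel \cite{SeidelLES} used the energy identity to force holomorphic sections to be horizontal. Our horizontal maps of graphs are relatives of the graph flows of Cohen and Norbury \cite{CN}. We take Godin's construction as given, and we use the standard transversality, breaking and gluing theorems of Floer theory in exact symplectic manifolds \cite{SeidelBook,Ritter,Abouzaid}.

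\section{Connections on admissible fat graphs}\label{sec:graphs}

Our aim in this section is Proposition \ref{prop:string}, which describes $\mu_S$ by flat connections on surfaces.

\subsection{Correspondences}

By a \emph{complex} $T$ we mean a finite cell complex whose cells are products of simplices, glued along faces. A \emph{family} over $T$ is smooth over each closed cell and compatible with faces.

Let $L$ be a local system of orientation lines on $T$. A \emph{correspondence} from $T$ to a space $Y$, of relative dimension $e$, consists of the following compatible data for each cell $\tau$:
\begin{itemize}
\item a compact manifold with corners $Z_\tau\to\tau$ of dimension $\dim\tau+e$, whose faces are the $Z_{\tau'}$ over the faces $\tau'$ of $\tau$;
\item a map $Z_\tau\to Y$;
\item an identification of the orientation line of $TZ_\tau-T\tau$ with $L$.
\end{itemize}
Choosing fundamental chains by induction on the cells gives a map $H_*(T;L)\to H_{*+e}Y$. It is independent of these choices and unchanged by transverse subdivision. The two ends of a correspondence over $T\times[0,1]$ give the same map.

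\subsection{Horizontal maps}

Let $N$ be a surface of type $S$ or an admissible fat graph in the sense of \cite[\S2.3]{Godin}. In either case $\din N\subset N$ is a subspace and $H^2(N,\din N;E)=0$ for every local system $E$.

A \emph{connection} on $N$ is a $1$-form $A$ with values in vector fields on $M$. On a graph we require compact support in the open edges, uniformly so in families. On a surface, the curvature of $A=a\,ds+b\,dt$ is
\[
F_A=(\partial_sb-\partial_ta+[a,b])\,ds\wedge dt .
\]
A map $q:N\to M$ is \emph{horizontal} if $dq=A(q)$.

\begin{definition}
A \emph{flat pair} $(\gamma,A)$ on $N$ is a connection $A$ with zero curvature together with a horizontal map $\gamma:\din N\to M$. For a family of flat pairs over a cell $\tau$, put
\[
Z_\tau=\{(x,q)\ :\ x\in\tau,\quad dq=A_x(q),\quad q|_{\din N}=\gamma_x\}.
\]
\end{definition}

A horizontal map is determined by its value at one point of each component, so $Z_\tau$ is compact. At $(x,q)\in Z_\tau$, linearizing the equation gives a flat connection $\nabla$ on $E=q^*TM$. For $v\in T_x\tau$, choose a section $\xi$ of $E$ which equals $\partial_v\gamma$ on $\din N$, and set
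\begin{equation}\label{eq:alpha}
\alpha_v=\nabla\xi-(\partial_vA)(q).
\end{equation}
Differentiating $F_A=0$ shows that $\alpha_v$ is closed. Differentiating $d\gamma=A(\gamma)$ shows that it pulls back to zero on $\din N$. We obtain a linear map
\[
\delta:T_x\tau\longrightarrow H^1(N,\din N;E),\qquad v\mapsto[\alpha_v].
\]
A family over a complex is \emph{regular} if $\delta$ is onto at every point of every $Z_\tau$.

This is an ordinary transversality condition. Take $N=\G$ to be a graph. Write $eV$, $eE$ and $eH$ for its \emph{extra} vertices, edges and half-edges, those not in $\din\G$. A horizontal path along an edge is determined by its midpoint. So $Z_\tau$ is the preimage of the diagonals under the \emph{matching map}
\begin{equation}\label{eq:match}
\tau\times M^{eE\sqcup eV}\longrightarrow (M\times M)^{eH},
\end{equation}
which records for each half-edge the end of the horizontal path and the value at the adjacent vertex. Its normal derivative along $M^{eE\sqcup eV}$ is the cellular coboundary of $(\G,\din\G)$, subdivided once, with coefficients in $E$. The induced map from $T_x\tau$ to the cokernel is $\delta$. Hence regularity means that \eqref{eq:match} is transverse to the diagonals. For a surface, the same holds after restricting to a spine.

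A regular family therefore gives a correspondence, with exact sequences
\begin{equation}\label{eq:tangent}
0\to H^0(N,\din N;E)\to TZ_\tau\to T\tau\xrightarrow{\ \delta\ }H^1(N,\din N;E)\to0 .
\end{equation}
Each cell of $N$ contributes one oriented fibre of $E$ to the cellular cochains. This gives an isomorphism of orientation lines
\begin{equation}\label{eq:det}
\det H^*(N,\din N;E)\cong\det(\chi_S)^{\otimes d},
\end{equation}
which is the one used in \cite[\S4.3]{Godin}.

We will use twice the following invariance. Suppose that a flat pair is pulled back along a homotopy equivalence $(N',\din N')\to(N,\din N)$. Horizontal maps are sections of a local system of sets, so the spaces $Z_\tau$ do not change. Neither do the groups $H^*(N,\din N;E)$, the map $\delta$ or the isomorphism \eqref{eq:det}.

\subsection{Comparison with the Thom collapse}

We recall the shape of Godin's construction \cite[\S\S3.1, 3.3, 3.6]{Godin}. The space $\fM_S\times M^{\din S}$ is modelled by a homotopy colimit of the spaces $M^{\din\G}$, over a thickening of the category of admissible fat graphs. Over a simplex whose most collapsed graph is $\G$, she considers
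\begin{equation}\label{eq:godin}
M^{\din\G}\times \R^n\longleftarrow M^{\din\G}\times M^{eE\sqcup eV}
\xrightarrow{\ \mathit{cst}\ }M^{\din\G}\times PM^{eE}\times M^{eV}\longleftarrow M^{\G}.
\end{equation}
The left map comes from an embedding $M^{eE\sqcup eV}\subset\R^n$, and $\mathit{cst}$ includes the constant paths in the path space $PM$. The normal bundle of the left map is extended to paths by evaluation at midpoints. The right map is the pullback of the diagonals in $(M\times M)^{eH}$.

She composes the Thom collapse of the left map, the map $\mathit{cst}$, and the Thom collapse of the right map. The thickening records choices which make these composites agree on faces. Then $\mu_S$ is obtained from the Thom isomorphism and restriction to the outgoing boundary.

\begin{lemma}\label{lem:regular}
Every homology class of Godin's homotopy colimit is carried by a complex $T$ with the following structure. Each cell $\tau$ has a graph $\G_\tau$ and a regular family of flat pairs on it, whose first component is the given map to $M^{\din\G_\tau}$. Each face $\tau'\subset\tau$ has a collapse $\varphi:\G_{\tau'}\to\G_\tau$, these collapses compose, and the family on $\tau'$ is pulled back by $\varphi$.
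\end{lemma}

\begin{proof}
Let $X(\G)$ be the space of flat pairs on $\G$. It is contravariant for collapses. Forgetting $A$ maps it onto the smooth maps $\din\G\to M$ which are locally constant near the vertices. These have the homotopy type of $M^{\din\G}$. The fibres are convex. There is a section: pick vector fields $V(y,w)$, smooth in $(y,w)\in TM$ and linear in $w$, with value $w$ at $y$, and take $A=V(\gamma,d\gamma)$ on $\din\G$ and $A=0$ elsewhere. So we may replace $M^{\din\G}$ by $X(\G)$.

By changing $A$ on an extra half-edge we can move the corresponding component of \eqref{eq:match} in any normal direction. By Sard's theorem, a smooth simplex of $X(\G)$ with regular boundary can be made regular by a deformation fixing its boundary. Hence regular simplices compute the homology of $X(\G)$, and of its product with any space of Godin's choices. They are preserved by collapses, by the invariance above. We may therefore use only regular simplices in the double complex which computes the homology of the homotopy colimit. Its generators are the cells $\Delta^m\times\Delta^l$ of the required complex.
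\end{proof}

\begin{lemma}\label{lem:thom}
On such a complex $T$, the operation $\mu_S$ is induced by the correspondence $(Z_\tau)$, mapped to $M^{\dout S}$ by restriction.
\end{lemma}

\begin{proof}
For $s\in[0,1]$, let $h_s:M^{eE}\to PM^{eE}$ send a collection of points to the paths which have these midpoints and are horizontal for $sA$. Then $h_0=\mathit{cst}$. Substitute $h_s$ for $\mathit{cst}$ in \eqref{eq:godin}. It preserves midpoints, so it still induces a map of Thom spaces.

The new composites still agree on faces. Indeed, on an edge collapsed by $\varphi$ the connection $\varphi^*A$ vanishes, so nothing has changed there. On the other edges, the tubular neighborhoods which Godin uses to compare the two middle maps are the identity \cite[\S3.3]{Godin}, so they commute with $h_s$. Her comparisons of the left maps and of the right maps do not involve the middle map. Thus her collapse is homotopic, over $T$, to the one built from $h_1$.

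For the latter, the preimage of the zero section in $\tau\times\R^n$ is $Z_\tau$, and it maps to $M^{\G_\tau}$ by $(x,q)\mapsto q$. The Thom class pulls back to the product of two classes: the Thom class of $M^{eE\sqcup eV}\subset\R^n$, and the pullback under \eqref{eq:match} of the Thom class of the diagonals. By transversality this product is the Thom class of $Z_\tau$, cooriented by \eqref{eq:tangent} and \eqref{eq:det}. So the Thom isomorphism returns the fundamental chains of the $Z_\tau$.
\end{proof}

\subsection{From graphs to surfaces}

A family $(\Sigma,\gamma)$ of surfaces of type $S$, with maps $\gamma:\din\Sigma\to M$, has a classifying map to $\fM_S\times M^{\din S}$.

\begin{proposition}\label{prop:string}
Every class in $H_*(\fM_S\times M^{\din S};\det(\chi_S)^{\otimes d})$ is carried by a regular family of flat pairs on surfaces, over a complex on which the correspondence $(Z_\tau)$ induces $\mu_S$.
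\end{proposition}

\begin{proof}
Take $T$ as in Lemma \ref{lem:regular}, and let $\Sigma\to T$ be the surface bundle classified by the map to $\fM_S$. Each fibre over $\tau$ is identified up to isotopy with the thickening of $\G_\tau$. This singles out a component of the space of homotopy equivalences
\[
r:(\Sigma_x,\din\Sigma_x)\longrightarrow(\G_\tau,\din\G_\tau)
\]
which send the base points of the incoming and outgoing boundary to the corresponding leaves. This component is contractible, since graphs are aspherical and each component of $S$ has a base point or a fundamental group with trivial centre.

By induction on cells we can thus choose maps $r_\tau:\Sigma|_\tau\to\G_\tau$ which restrict to $\varphi\circ r_{\tau'}$ over each face. We smooth them at each step, relative to the boundary, over the open edges. Then $(\gamma\circ r_\tau,r_\tau^*A)$ is smooth, because $\gamma$ is constant and $A$ vanishes near the vertices. It is a flat pair, because $r_\tau^*A$ is locally pulled back from an interval. These pairs agree on faces. By invariance, the resulting family is regular and has the same spaces $Z_\tau$.

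On an incoming or outgoing circle, $r_\tau$ is a based loop homotopic to the boundary cycle of $\G_\tau$, and the space of such loops is contractible. So composition with $r_\tau$ realizes Godin's identifications of the incoming and outgoing mapping spaces with $M^{\din S}$ and $M^{\dout S}$. Now apply Lemma \ref{lem:thom}.
\end{proof}

\section{Construction of the Floer correspondence}\label{sec:floer}

We now turn to $T^*M$. After recalling the operations $\nu_S$, we define a third operation $\theta_S$ using compact surfaces. The following two sections compare it with $\mu_S$ and with $\nu_S$.

\subsection{Floer data}

Write points of $T^*M$ as $(q,p)$, and let $\lambda=p\,dq$ and $\omega=d\lambda$. Define $X_H$ by $\omega(\cdot,X_H)=dH$. Fix a metric on $M$ and a smooth function $f\geq0$ on $T^*M$ which equals $|p|$ for $|p|\geq1$. Our almost complex structures $J$ are compatible with $\omega$ and may depend on the point of the surface. For $|p|\geq1$ they equal a fixed one, which is invariant under scaling and satisfies $d|p|\circ J=-\lambda$.

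Let $\Sigma$ be a Riemann surface with boundary, possibly with cylindrical ends. Let $\partial_0\Sigma$ be the union of the boundary components which are not incoming circles. Incoming circles are parameterized along the boundary orientation and outgoing ones against it. We use Hamiltonian-valued $1$-forms
\[
K=\langle p,A\rangle+f\beta+K_0,
\]
where $A$ is a connection, $\beta$ is a real $1$-form and $K_0$ is supported in $\{|p|<1\}$. Given $\gamma:\din\Sigma\to M$, we consider maps $u=(q,p):\Sigma\to T^*M$ with
\begin{equation}\label{eq:floer}
(du-X_K)^{0,1}=0,\qquad q=\gamma\ \text{ on }\din\Sigma,\qquad p=0\ \text{ on }\partial_0\Sigma .
\end{equation}
The curvature of $K$ is $R_K=(\partial_sK_t-\partial_tK_s+\omega(X_{K_s},X_{K_t}))\,ds\wedge dt$. Expanding $\omega(\partial_su-X_{K_s},\partial_tu-X_{K_t})$ gives the energy identity for a solution on a compact region $\Sigma'$:
\begin{equation}\label{eq:energy}
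\frac12\int_{\Sigma'}|du-X_K|^2=\int_{\partial\Sigma'}\bigl(u^*\lambda-K(u)\bigr)+\int_{\Sigma'}R_K(u).
\end{equation}
For $|p|\geq1$ we have
\begin{equation}\label{eq:curv}
R_K=\langle p,F_A\rangle+|p|\,d\beta+\bigl(X_{\langle p,A\rangle}|p|\bigr)\wedge\beta .
\end{equation}

\begin{definition}
The pair $(A,\beta)$ is \emph{subflat} if the following hold for $|p|\geq1$.
\begin{enumerate}
\item $R_K\leq0$.
\item $\langle p,d\gamma-A(\gamma)\rangle\leq|p|\beta$ along the incoming circles, for $p\in T^*_\gamma M$.
\end{enumerate}
\end{definition}

For $A=0$ this says that $d\beta\leq0$, and that $\beta\geq|d\gamma|$ along the incoming circles. For a flat pair $(\gamma,A)$, the pair $(A,0)$ is subflat.

\subsection{The Floer operations}\label{sub:operations}

In this subsection the data are subflat with $A=0$. On each end $K=H\,dt$, where $H$ is nondegenerate and equals $a|p|$ for $|p|\geq1$. The slope $a>0$ is not the length of a closed geodesic. Inputs sit at $s=+\infty$ and outputs at $s=-\infty$. Solutions stay in $\{|p|\leq1\}$ by Lemma \ref{lem:max}, and there is no bubbling by exactness. So the usual counts are defined for generic $K_0$ and $J$. Symplectic homology is the colimit of the groups $HF_*(H)$ as $a\to\infty$.

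To define $\nu_S$, take a family of surfaces of type $S$ and replace the incoming and outgoing circles by cylindrical ends. The free boundary maps to the zero section. Since $S$ has positive boundary, forms $\beta$ with $d\beta\leq0$ exist once the output slopes are large, and they form a convex set. Count solutions over the cells of the family, constraining $q$ at the incoming points and evaluating it at the outgoing points. Here and below, evaluation maps are turned into chains by Morse theory on $M$, or on a manifold of piecewise geodesics as in \cite{Abouzaid}.

The map $\Psi$ counts solutions on $[0,\infty)\times S^1$ with boundary on the zero section, and records the boundary loop. We use the following result.

\begin{theorem}[Viterbo's theorem, in the form proved by Abouzaid \cite{Abouzaid}]\label{thm:viterbo}
With signs twisted by $w_2(M)$, the map $\Psi:SH_*(T^*M)\to H_*LM$ is an isomorphism.
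\end{theorem}

In the other direction, take a family of smooth loops $\gamma$ over a complex and a slope $a>\max|\gamma'|$. Count solutions on $(-\infty,0]\times S^1$, with the boundary as an incoming circle. This defines
\[
\Phi:H_*LM\longrightarrow SH_*(T^*M).
\]

We recall where the signs come from \cite[Chapter 8]{FOOO}, \cite{WW}. On a compact surface, the linearization of \eqref{eq:floer} is a Cauchy-Riemann operator $D$ on $E\otimes\mathbb{C}$, where $E=q^*TM$. Its boundary conditions are $iE$ on incoming circles and $E$ on $\partial_0\Sigma$, and sections vanish at incoming points. Twisting by $w_2(M)$ means using the canonical spin structure of $E\oplus E$ as a relative spin structure. This identifies the orientation line of $\det D$ with a line which depends only on the surface and on $d$. These lines form the local system $o_S$. The identification is defined for every oriented bundle $E$ of rank $d$, is natural and continuous in families, and is compatible with gluing along cylindrical ends. We grade $SH_*$ so that $\Psi$ and $\Phi$ have degree zero. With this grading, $o_S$ is also the local system for $\nu_S$.

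\subsection{Compact surfaces}

Let $(\Sigma,\gamma)$ be a family of compact surfaces of type $S$ over a complex $T$. We now allow any subflat pair $(A,\beta)$.

\begin{lemma}\label{lem:connect}
Families of subflat pairs exist, and any two are joined by a path of such families.
\end{lemma}

\begin{proof}
Let $A_0,A_1$ be two families of connections and $A_s=(1-s)A_0+sA_1$. Choose metrics on the surfaces. By \eqref{eq:curv} and compactness there is a constant $C\geq1$ such that $(A_s,\beta)$ is subflat for all $s\in[0,1]$ whenever
\begin{equation}\label{eq:large}
-d\beta\geq C(1+|\beta|)\,\vol,\qquad \beta(e)\geq C,
\end{equation}
where $e$ is the positive unit tangent of the incoming circles.

Every component of a fibre meets $\partial_0\Sigma$. So there is a unique function $h$ with $\operatorname{div}\nabla h=1$, which vanishes on $\partial_0\Sigma$ and has outward normal derivative $-1$ on the incoming circles. It varies smoothly in the family. Put
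\[
v=e^{C^2h}\nabla h,\qquad \beta'=-\iota_v\vol .
\]
Then $\beta'(e)=e^{C^2h}>0$, and
\[
-d\beta'=e^{C^2h}\bigl(1+C^2|\nabla h|^2\bigr)\vol\ \geq\ \bigl(\tfrac12e^{C^2h}+C|\beta'|\bigr)\vol .
\]
Hence a large multiple $\beta_*$ of $\beta'$ satisfies \eqref{eq:large}. This proves existence.

For fixed $A$, being subflat is a convex condition on $\beta$. So two subflat pairs are joined by the straight segments
\[
(A_0,\beta_0)\longrightarrow(A_0,\beta_*)\longrightarrow(A_1,\beta_*)\longrightarrow(A_1,\beta_1).\qedhere
\]
\end{proof}

Choose complex structures and subflat data over $T$. Let $\mathcal{M}_\tau$ be the space of pairs $(x,u)$, where $x\in\tau$ and $u$ solves \eqref{eq:floer} on $\Sigma_x$. It is compact by Lemma \ref{lem:compact}. Call the data \emph{regular} if the parameterized linearization is onto over every cell. On each component of the surface, a solution meets the zero section, near which $K_0$ is arbitrary. So regularity can be achieved by perturbing $K_0$ cell by cell, leaving it unchanged on any subcomplex where it already holds. The $\mathcal{M}_\tau$ then form a correspondence from $T$ to $M^{\dout S}$.

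\begin{proposition}\label{prop:theta}
There is a homomorphism
\[
\theta_S:H_*(\fM_S\times M^{\din S};o_S)\longrightarrow H_*(M^{\dout S})
\]
which is induced by $(\mathcal{M}_\tau)$ for every family $(\Sigma,\gamma)$ and every choice of regular subflat data.
\end{proposition}

\begin{proof}
The complex structures, $J$ and $K_0$ range over contractible spaces. By Lemma \ref{lem:connect}, any two choices of regular data extend to subflat data over $T\times[0,1]$, which we can make regular relative to the ends. So the induced map on $H_*(T;o_S)$ does not depend on the data. It is compatible with subcomplexes and subdivisions. Every homology class of $\fM_S\times M^{\din S}$, and every homology between two cycles, is carried by a family over a complex. Hence these maps assemble to $\theta_S$.
\end{proof}

\section{Flat connections and orientability}\label{sec:flat}

We now compute $\theta_S$. Throughout this section $(\gamma,A)$ is a family of flat pairs on compact surfaces and $K=\langle p,A\rangle$. The complex structures and $J$ are arbitrary.

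\subsection{The moduli spaces}

\begin{lemma}\label{lem:equal}
The map $q\mapsto(q,0)$ is a bijection $Z_\tau\to\mathcal{M}_\tau$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:energy} to a solution on all of $\Sigma$. The curvature is $\langle p,F_A\rangle=0$. The boundary integrand is $\langle p,dq-A(q)\rangle$. It vanishes on the incoming circles because $\gamma$ is horizontal, and on $\partial_0\Sigma$ because $p=0$. So $du=X_K$.

The vector fields $X_K$ are the cotangent lifts of the vector fields $A$. Thus $q$ is horizontal, and $p$ satisfies a linear ordinary differential equation along every path. Each component meets $\partial_0\Sigma$, so $p=0$ everywhere. Conversely, $(q,0)$ satisfies $du=X_K$ whenever $q$ is horizontal.
\end{proof}

Next we compare the two linearizations. Along the zero section, $u^*T(T^*M)=E\oplus E^*$. The linearization of $du-X_K$ is the flat connection $\nabla$ on $E$ together with its dual on $E^*$. We denote the sum by $\nabla$ as well. It preserves $\omega$ and the two Lagrangian subbundles $E$ and $E^*$. Since $du-X_K=0$, the derivative of $J$ does not contribute, and
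\[
D\xi=(\nabla\xi)^{0,1}.
\]
The domain of $D$ consists of the sections which lie in $E^*$ on incoming circles, lie in $E$ on $\partial_0\Sigma$, and vanish at incoming points.

Let $\Omega^0$ be the space of sections of $E$ which vanish on $\din\Sigma$. Let $\Omega^1_{\mathit{cl}}$ be the space of closed $E$-valued $1$-forms which pull back to zero on $\din\Sigma$. The complex $\nabla:\Omega^0\to\Omega^1_{\mathit{cl}}$ computes $H^*(\Sigma,\din\Sigma;E)$. It maps to the two-term complex $D$ by $\xi\mapsto\xi$ and $\alpha\mapsto\alpha^{0,1}$.

\begin{lemma}\label{lem:linear}
This chain map induces isomorphisms
\[
H^0(\Sigma,\din\Sigma;E)\cong\ker D,\qquad H^1(\Sigma,\din\Sigma;E)\cong\operatorname{coker}D .
\]
\end{lemma}

\begin{proof}
Suppose that $D\xi=\alpha^{0,1}$ with $\alpha\in\Omega^1_{\mathit{cl}}$. Then $\eta=\alpha-\nabla\xi$ is complex linear, so
\[
\int_\Sigma|\eta|^2=\int_\Sigma\omega(\eta\wedge\eta)
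=\int_\Sigma\omega(\alpha\wedge\alpha)+\int_{\partial\Sigma}\omega(\xi,\nabla\xi-2\alpha).
\]
The second equality is Stokes' theorem, using that $\alpha$ and $\nabla\xi$ are closed. The first term on the right vanishes because $E$ is Lagrangian. On each boundary circle, $\xi$ and the tangential parts of $\nabla\xi$ and $\alpha$ lie in one Lagrangian subbundle: $E^*$ on incoming circles and $E$ on $\partial_0\Sigma$. So the boundary term vanishes too, and $\alpha=\nabla\xi$.

The $E^*$-component of $\xi$ is then parallel and zero on $\partial_0\Sigma$, hence zero. So $\xi\in\Omega^0$. This proves injectivity on $H^1$. The case $\alpha=0$ proves the statement about $H^0$.

The boundary conditions $E$ and $E^*$ extend over $\Sigma$ as complementary Lagrangian subbundles, so the Maslov index is zero. If there are $m$ incoming points, the Riemann-Roch theorem gives
\[
\operatorname{ind}D=d\,(\chi(\Sigma)-m)=\dim H^0(\Sigma,\din\Sigma;E)-\dim H^1(\Sigma,\din\Sigma;E).
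\]
Therefore the injection on $H^1$ is onto.
\end{proof}

\begin{lemma}\label{lem:floerregular}
If the family of flat pairs is regular, then the Floer data are regular, and $\mathcal{M}_\tau=Z_\tau$ as manifolds with corners.
\end{lemma}

\begin{proof}
Vary the parameter in a direction $v\in T_x\tau$. To follow the boundary condition, vary $u$ by a section $\xi$ of $E$ which equals $\partial_v\gamma$ on $\din\Sigma$. The derivatives of the complex structure and of $J$ are multiplied by $du-X_K=0$. So the derivative of \eqref{eq:floer} is $\alpha_v^{0,1}$, with $\alpha_v$ as in \eqref{eq:alpha}. By Lemma \ref{lem:linear}, the resulting map $T_x\tau\to\operatorname{coker}D$ is $\delta$, which is onto. The exact sequence for $T\mathcal{M}_\tau$ is thereby identified with \eqref{eq:tangent}. Hence the smooth bijection of Lemma \ref{lem:equal} is a diffeomorphism.
\end{proof}

\subsection{Relation between $o_S$ and $\det(\chi_S)$}

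Lemma \ref{lem:linear} applies to any flat oriented bundle $E$ of rank $d$ on $\Sigma$. Together with \eqref{eq:det} it gives isomorphisms of orientation lines
\begin{equation}\label{eq:orient}
o_S\cong\det D\cong\det H^*(\Sigma,\din\Sigma;E)\cong\det(\chi_S)^{\otimes d}.
\end{equation}

\begin{lemma}\label{lem:orient}
The composite \eqref{eq:orient} is independent of $E$, of $J$ and of the complex structure. It is an isomorphism of local systems on $\fM_S$.
\end{lemma}

\begin{proof}
Each of the three isomorphisms is continuous in the data. For the middle one, this holds because it is induced by a continuous family of quasi-isomorphisms of Fredholm complexes. So the composite is locally constant. On each component of $\Sigma$, the flat oriented bundles come from homomorphisms of a free group to the connected group $GL_d^+(\R)$. These form a connected space, as do the choices of $J$ and of the complex structure. This proves independence. The construction is natural for diffeomorphisms of the surface, so it gives a map of local systems.
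\end{proof}

\begin{proposition}\label{prop:compute}
Under \eqref{eq:orient} we have $\theta_S=\mu_S$.
\end{proposition}

\begin{proof}
Represent a class by a regular family of flat pairs as in Proposition \ref{prop:string}. The data $K=\langle p,A\rangle$ are subflat, and regular by Lemma \ref{lem:floerregular}. So they compute $\theta_S$, by Proposition \ref{prop:theta}. By Lemmas \ref{lem:floerregular} and \ref{lem:orient}, $(\mathcal{M}_\tau)$ and $(Z_\tau)$ are the same correspondence, including orientations.
\end{proof}

\section{Gluing the operations}\label{sec:gluing}

It remains to relate compact surfaces to punctured ones. We then deduce the results of the introduction.

\subsection{Cotangent bundles}

\begin{lemma}\label{lem:glue}
We have $\Psi\circ\nu_S\circ(1\otimes\Phi)=\theta_S$.
\end{lemma}

\begin{proof}
Represent a class of $\fM_S$ and the input classes by families over complexes, and let $T$ be the product of these complexes. Choose regular data for the maps $\Phi$, $\nu_S$ and $\Psi$ with matching Hamiltonians on the ends. Glue the half-cylinders to the punctured surfaces along necks of length $\ell\in[1,\infty)$.

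For each $\ell$ this gives a family $(\Sigma,\gamma)$ of compact surfaces of type $S$, classified by the product map $T\to\fM_S\times M^{\din S}$. The glued data have $A=0$ and are subflat, since this is a local condition. Perturb $K_0$ so that the data are regular at $\ell=1$ and as a family in $\ell$.

By Lemma \ref{lem:max}, all solutions lie in $\{|p|\leq1\}$. The curvature vanishes on the necks, so \eqref{eq:energy} bounds their energy independently of $\ell$. There are no bubbles, since fibres and the zero section are exact. So solutions can degenerate only by breaking along the necks as $\ell\to\infty$.

Couple the outputs to Morse trajectories and consider the one-dimensional moduli spaces. By the gluing theorem, their ends at $\ell=\infty$ are the terms of $\Psi\circ\nu_S\circ(1\otimes\Phi)$, with the signs of section \ref{sub:operations}. Their ends at $\ell=1$ compute $\theta_S$, by Proposition \ref{prop:theta}. The other ends come from faces of cells and from broken Morse trajectories. So the count of rigid solutions with $\ell$ free is a chain homotopy between the two sides.
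\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemma \ref{lem:glue} and Proposition \ref{prop:compute} give
\[
\Psi\circ\nu_S\circ(1\otimes\Phi)=\mu_S .
\]
Take for $S$ the cylinder, with the class of a point. Both $\nu_S$ and $\mu_S$ are then the identity, so $\Psi\circ\Phi=1$ once the overall sign of $\Phi$ is suitably fixed. By Theorem \ref{thm:viterbo}, $\Phi=\Psi^{-1}$. For general $S$, the displayed formula is now \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:constant}]
Fix an outgoing circle. By hypothesis there is another boundary component which is an outgoing circle or contains free boundary. There the slope, or the integral of $\beta$, can be taken as large as Stokes' theorem requires. So we can define $\nu_S$ with a Hamiltonian $H$ at our fixed circle whose slope is less than the length of every closed geodesic.

For such an $H$, the spaces $HF_*(H)$ and $H_*M$ have the same dimension. On constant loops $\Phi$ factors through $HF_*(H)$, and $\Psi\circ\Phi=1$. So $\Psi$ maps $HF_*(H)$ onto the subspace $H_*M\subset H_*LM$. By Theorem \ref{thm:main}, the corresponding tensor factor of the image of $\mu_S$ lies in $H_*M$. This holds for every outgoing circle, and the corollary follows because $k$ is a field.
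\end{proof}

\subsection{Exact Lagrangians}

We deduce Theorem \ref{thm:exact} from Viterbo's restriction map. Ritter \cite{Ritter} showed that this map respects the operation of one surface. His argument confines individual solutions, so it also applies to families. We give it in our notation.

\begin{proof}[Proof of Theorem \ref{thm:exact}]
By the hypothesis on $M$ and $k$, no twisting is needed. Change the Liouville form by an exact form and rescale the metric of $M$, so that $W$ contains $\{|p|\leq2\}$ with its form $\lambda$. Let $r\geq1$ be the radial coordinate on the end of the completion of $W$. Define a function $F\geq0$ on the completion as follows.
\begin{itemize}
\item For $|p|\leq3/2$, it equals $f$.
\item For $3/2\leq|p|\leq2$, it is an increasing concave function of $|p|$. It is constant on the rest of $W$.
\item On the end, it is a convex function of $r$ whose slope grows from $0$ at $r=1$ to $1$ for $r\geq5/4$.
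\end{itemize}
For generic $a\to\infty$, small perturbations of the Hamiltonians $aF$ compute $SH_*(W)$. Call an orbit \emph{inner} if it lies in $\{|p|<1\}$, and \emph{outer} otherwise. A nonconstant outer orbit has action $\int(\lambda-aF\,dt)=a(\rho F'(\rho)-F(\rho))$, where $\rho$ is $|p|$ or $r$. A constant one has action $-aF$. All these actions are negative.

Use $K=F\beta+K_0$, with $K_0=0$ and $J$ as before on $1\leq|p|\leq3/2$. Take $d\beta<0$ away from the ends. We can then choose the outer part of $K_0$ so small that $R_K\leq0$ outside $\{|p|<1\}$.

Let $u$ be a solution all of whose output orbits are inner. Apply the computation of Lemma \ref{lem:max} to the part of $u$ outside $\{|p|<c\}$, for a regular value $c\in(1,3/2)$. Its energy is at most the sum of the actions of the outer inputs. So there are no outer inputs, and then $u$ lies in $\{|p|\leq1\}$ as in that lemma.

Applied to cylinders, this shows that the outer orbits span a subcomplex, preserved by continuation maps, with quotient the Floer complex of $T^*M$. The quotient map induces $\mathit{res}:SH_*(W)\to SH_*(T^*M)$. Applied to a family of surfaces, it shows that $\mathit{res}$ commutes with $\nu_S$. Applied to half-cylinders, it shows that $\Psi_W=\Psi\circ\mathit{res}$. The result now follows from Theorem \ref{thm:main}.
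\end{proof}

\appendix
\section{A priori estimates}

\subsection{The maximum principle}

The first estimate is the integrated maximum principle of Abouzaid and Seidel \cite[Lemma 7.2]{AbS}, with one more boundary term.

\begin{lemma}\label{lem:max}
For subflat data with $A=0$, on any of the surfaces used above, every solution of \eqref{eq:floer} which converges to orbits on the ends lies in $\{|p|\leq1\}$.
\end{lemma}

\begin{proof}
Each component has an end or meets $\partial_0\Sigma$, so it has points where $|p|<1$. If the lemma fails, $|p|\circ u$ therefore attains a regular value $c>1$, which we take to be regular on the boundary as well. Apply \eqref{eq:energy} to the compact region $\Sigma'=\{|p|\geq c\}$. The curvature term is at most zero, and so is the boundary term along incoming circles.

Let $e$ be a positive tangent vector to the rest of $\partial\Sigma'$, where $|p|=c$, and let $j$ be the complex structure. Put $Y=du-X_K$. We have $\lambda(X_K)=K$ and $d|p|(X_K)=0$ there. Hence
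\[
(u^*\lambda-K)(e)=\lambda(Ye)=-d|p|(JYe)=-d(|p|\circ u)(je)<0,
\]
because $je$ points into $\Sigma'$. So the energy is negative, which is absurd.
\end{proof}

\subsection{Compactness for all subflat data}

When $A\neq0$, the flow of $X_K$ does not preserve $|p|$, and the preceding proof fails. On a compact surface we can use the energy instead.

\begin{lemma}\label{lem:compact}
For a compact family of compact surfaces with positive boundary and subflat data, the space of solutions of \eqref{eq:floer} is compact in the $C^\infty$ topology.
\end{lemma}

\begin{proof}
Both integrands on the right of \eqref{eq:energy} are at most zero for $|p|\geq1$ and bounded for $|p|\leq1$. So the energy, measured in the metric $\omega(\cdot,J\cdot)$, is uniformly bounded.

Let $g$ be a metric on $T^*M$ which equals $\omega(\cdot,J\cdot)/|p|$ for $|p|\geq1$. It is complete. On that region $g$, $J$ and $X_K$ are invariant under scaling, so $J$ and $X_K$ are bounded with all derivatives with respect to $g$. We claim that $|du|_g$ is uniformly bounded.

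If not, take solutions $u_n$ for which the maximum of $|du_n|_g$, attained at $z_n$, tends to infinity. Rescale the domain around $z_n$ so that this maximum becomes one. The Hamiltonian term then tends to zero, and the moving fibres converge to a fixed fibre. Let $\rho_n$ be the value of $|p|$ at $u_n(z_n)$. After passing to a subsequence there are two cases.

Suppose that $\rho_n\to\infty$. Divide $p$ by $\rho_n$. The rescaled maps converge to a nonconstant holomorphic plane or half-plane in the complement of the zero section. Scaling multiplies $\omega$ by $\rho_n$, so the energy of $u_n$ is at least a positive constant times $\rho_n$. This contradicts the energy bound.

Suppose that $\rho_n$ is bounded. The limit is a nonconstant holomorphic plane or half-plane of finite area in $T^*M$, with boundary on a fibre or on the zero section. The manifold and these Lagrangians are conical at infinity, hence geometrically bounded. By monotonicity and removal of singularities \cite{Sikorav}, the limit extends to a sphere or a disc. As $\lambda$ vanishes on its boundary, its area is zero. This is again a contradiction, and the claim follows.

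Each component of the surface has a point which maps to the zero section. So the gradient bound keeps all solutions in a fixed compact set. Elliptic regularity then bounds all higher derivatives.
\end{proof}

\end{document}
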